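\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\df}{def}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\title{Counting Triangle-Free Graphs with a Given Number of Edges\\ throughout the Critical Window}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the number of triangle-free graphs with $n$ vertices and average degree $b\sqrt n$, up to a factor $\exp(o(n^{3/2}))$, for every constant $b>0$. There is exactly one phase transition, at $b_*=1.4199\ldots$, where the fraction of edges in the maximum cut of a typical such graph jumps from $1/2$ to $0.974\ldots$. This settles, for triangles in $G(n,m)$, a problem of Jenssen, Perkins, Potukuchi and Simkin. We reduce the count to a variational problem by cutting the law of each neighborhood into slices and analyzing their top links. We then solve the variational problem by two spectral arguments that cover complementary ranges of the triangle density.
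\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

A {\bf kernel} is a bounded symmetric measurable function $U:[0,1]^2\to[0,\infty)$ with $\int U=1$. Its {\bf entropy} and {\bf triangle density} are
\[
H(U)=\int U\log U,\qquad \tau(U)=\int U(x,y)U(y,z)U(z,x)\,dx\,dy\,dz .
\]
For $\beta>0$ we put $J_\beta(U)=3H(U)+\beta\tau(U)$. A graph $G$ with $n$ vertices and $m$ edges gives a kernel $U_G$, the step function of $\frac{n^2}{2m}A_G$, where $A_G$ is the adjacency matrix. The {\bf cut distance} between $U$ and $U'$ is the infimum, over measure-preserving relabelings of $U'$, of $\sup_{S,T}|\int_{S\times T}(U-U')|$.

\begin{definition}[Two-block kernels]
For $\rho\in[0,1]$ let $U_\rho(x,y)=1-\rho\chi(x)\chi(y)$, where $\chi$ is $1$ on one half of $[0,1]$ and $-1$ on the other. Thus $U_0\equiv1$, $\tau(U_\rho)=1-\rho^3$, and
\[
H(U_\rho)=I(\rho):=\tfrac12(1+\rho)\log(1+\rho)+\tfrac12(1-\rho)\log(1-\rho).
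\]
\end{definition}

The function $3I(\rho)/\rho^3$ is strictly convex on $(0,1)$, as its power series shows. We write $\rho_*$ for its minimizer and $\beta_*$ for its minimum:
\[
\rho_*\approx0.948059,\qquad \beta_*=\frac{\artanh\rho_*}{\rho_*^2}\approx2.01625,\qquad b_*:=\sqrt{\beta_*}\approx1.4199 .
\]

\paragraph{Triangle-free graphs.}
Let $G(n,m)$ be a uniformly random graph on $[n]$ with $m$ edges. Counting triangle-free graphs with $m$ edges is the same as estimating the probability that $G(n,m)$ is triangle-free. For $m\ll n^{3/2}$ the logarithm of this probability is asymptotically minus the expected number of triangles. For $m\gg n^{3/2}$ a typical triangle-free graph is nearly bipartite; see \cite{JLR,PS,Luczak,OPT,JPP}. The change happens in the \emph{critical window}
\[
m=(b/2+o(1))\,n^{3/2},\qquad b>0\text{ fixed},
\]
which is our setting throughout. Let $\widehat\varphi(b)=\liminf n^{-3/2}\log\Pr[G(n,m)\text{ is triangle-free}]$.

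\begin{theorem}[\cite{JPPS1}]
If $b<0.481$ then $\widehat\varphi(b)=-b^3/6$. The function $\widehat\varphi$ fails to be analytic at some $b>0$.
\end{theorem}

In \cite{JPPS2} it is posed as an open problem, for both $G(n,p)$ and $G(n,m)$, to show that the non-analytic point is unique and to locate it. Kwan and Pham \cite{KP} recently did this for triangles in $G(n,p)$. Their answer does not carry over to $G(n,m)$. The transition in $G(n,p)$ is of first order, and the conditioned graph skips all average degrees between about $1.15\sqrt n$ and $2.17\sqrt n$. We solve the problem for $G(n,m)$, and find that its transition lies inside the skipped interval.

\subsection{Main results}

Set $\rho(b)=0$ for $b<b_*$. For $b\ge b_*$ let $\rho(b)\in[\rho_*,1)$ be the largest root of $\rho=\tanh(b^2\rho^2)$.

\begin{theorem}[Main]\label{thm:main}
Fix $b>0$, let $m=(b/2+o(1))n^{3/2}$ and let $\rho=\rho(b)$. The number of triangle-free graphs on $[n]$ with $m$ edges is
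\[
\binom{\binom n2}{m}\exp\Big(-\Big[\frac b2 I(\rho)+\frac{b^3}{6}(1-\rho^3)+o(1)\Big]n^{3/2}\Big).
\]
If $b\ne b_*$ and $G$ is a uniformly random such graph, then $U_G\to U_\rho$ in cut distance, in probability.
\end{theorem}

\begin{corollary}\label{cor:main}
The function $\widehat\varphi$ is analytic on $(0,\infty)\setminus\{b_*\}$, and its derivative jumps at $b_*$. For $b\neq b_*$, with high probability the maximum cut of $G$ contains a fraction $(1+\rho(b))/2+o(1)$ of the edges.
\end{corollary}

The proof has a probabilistic half and an analytic half. The probabilistic half consists of the next two theorems, in which $\beta=b^2$ and $\phi=\inf_U J_\beta(U)$. Note that $\phi\le J_\beta(U_1)=3\log2$.

\begin{theorem}\label{thm:upper}
The probability that $G=G(n,m)$ is triangle-free is at most $\exp(-(b\phi/6-o(1))n^{3/2})$. Moreover, fix $\eta\in(0,\frac12]$ and call $G$ \emph{far} if $U_G$ is not within cut distance $3\eta$ of any kernel $U\le 2e^{12}$ with $J_\beta(U)\le\phi+2\eta$. Then $G$ is triangle-free and far with probability at most $\exp(-(b(\phi+\eta)/6-o(1))n^{3/2})$.
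\end{theorem}

\begin{theorem}\label{thm:lower}
For each $\rho\in[0,1)$, the probability that $G(n,m)$ is triangle-free is at least $\exp(-(bJ_\beta(U_\rho)/6+o(1))n^{3/2})$.
\end{theorem}

The analytic half is a sharp inequality between entropy and triangle density. Let $\tau_*=1-\rho_*^3\approx0.14787$ and
\[
\gamma(\tau)=\begin{cases} I\big((1-\tau)^{1/3}\big)&0\le\tau\le\tau_*,\\ \beta_*(1-\tau)/3&\tau\ge\tau_*.\end{cases}
\]
At $\tau=1-\rho^3\le\tau_*$ we have $-3\gamma'(\tau)=\artanh(\rho)/\rho^2$, which has positive derivative in $\rho$ on $[0.948,1)$. So $\gamma$ is convex, and it is continuously differentiable on $(0,\infty)$.

\begin{theorem}\label{thm:ineq}
Every kernel satisfies $H(U)\ge\gamma(\tau(U))$. If equality holds and $\tau(U)>0$, then $U$ is a relabeling of $U_\rho$ for some $\rho\in\{0\}\cup[\rho_*,1)$.
\end{theorem}

\subsection{Related work and discussion}

\paragraph{Slices and top links.}
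Kocurek, Oveis Gharan and Tjowasi \cite{KOT} sample from the hardcore model on random regular bipartite graphs beyond the uniqueness threshold. They fix the number of occupied vertices on one or both sides. On such a slice the large eigenvalues of the graph do no harm, and each link of codimension two is governed by the rest of the spectrum; see also \cite{NP}. Lemma~\ref{lem:slice} carries this idea over to the parts of a regular partition, and it borrows their use of Jensen's inequality to normalize a weighted link. We need the free energy of a slice rather than a mixing time, so an interpolation takes the place of trickle-down. The view of a neighborhood as a hardcore model, and the softened constraint, come from \cite{JPPS1}.

\paragraph{Variational problems.}
Variational formulas for $G(n,p)$ in the critical window were proved, far more generally, in \cite{KP} and \cite{JPPS3}. Theorems~\ref{thm:upper} and~\ref{thm:lower} are the counterparts that we need at a fixed number of edges, and we claim no novelty for their form. The main new result is Theorem~\ref{thm:ineq}.

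The closest earlier results are the solution of the $G(n,p)$ problem in \cite{KP} and the solution by Huang and Li \cite{HL} of the sparse lower-tail problem for triangles, studied also in \cite{Zhao,Chin}. In both problems the edge density is free. After normalization, the optimizer jumps from $U_0$ to $U_\rho$ with $\rho>0.999$ in the first problem and $\rho\approx0.96$ in the second. So they identify the minimizers of $J_\beta$ for some values of $\beta$, but not near $\beta_*$. Reweighting the vertices of a minimizer goes back to Zykov symmetrization, and the resulting first-order condition is also used in \cite{HL}. Two-block optimizers occur in the dense edge--triangle model as well \cite{NRS}.

We do not determine which phase dominates at $b=b_*$, and we do not treat forbidden graphs other than the triangle.

\subsection{Proof overview}

\paragraph{Part (i): Overview of Theorem~\ref{thm:upper}.}
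Prescribing the densities $U$ between the parts of a regular partition costs a factor $e^{-mH(U)}$. We then reveal the vertices in order. The earlier neighbors of each vertex must form an independent set. Once we fix how many of them lie in each part, they are a uniform element of a slice. In a top link of that slice the two free vertices have spread-out laws, so by regularity they are adjacent about as often as their two parts are. This gives a Poisson estimate on every slice, for every value of $b$.

\paragraph{Part (ii): Overview of Theorem~\ref{thm:ineq}.}
We take a minimizer of $H-\gamma(\tau)$. It satisfies $U=\kappa e^{-\beta\sigma}$, where $\sigma$ is the codegree kernel. Hence any inequality in one real variable that is quadratic in $(U,\log U)$ turns into an inequality for the spectrum of $U$. Four such inequalities exclude $\tau\ge0.27$. For $\tau\le0.27$ we use one that is tight at $U_\rho$. The obstacle there is that the degrees of $U$ may vary. We overcome it by weighting each vertex by its number of triangles, which at a minimizer is a decreasing affine function of its degree. Every numerical claim below concerns an explicit function of one variable.

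\paragraph{Part (iii): Deducing Theorem~\ref{thm:main}.}
\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
Kernels with $\tau>1$ have $J_\beta>J_\beta(U_0)$. The others have $J_\beta\ge3\gamma(\tau)+\beta\tau$ by Theorem~\ref{thm:ineq}. On $[0,1]$ this convex function is minimized at $\tau=1-\rho(b)^3$, and only there if $b\ne b_*$. So $\phi=J_\beta(U_{\rho(b)})$, and for $b\neq b_*$ the minimizer is unique up to relabeling. Theorems~\ref{thm:upper} and~\ref{thm:lower} now give the count.

They also show that, for each $\eta$, a random triangle-free graph is far with probability $o(1)$. By Fact~\ref{fact:compact} below, the kernels $U\le2e^{12}$ with $J_\beta(U)\le\phi+2\eta$ converge to $U_{\rho(b)}$ as $\eta\to0$. This proves convergence in cut distance, and the maximum cut is continuous in that distance. Finally, $\rho(b)$ is analytic for $b>b_*$ by the inverse function theorem, and $\widehat\varphi\,'$ jumps by $\beta_*\rho_*^3/3$ at $b_*$.
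\end{proof}

\subsection{Structure of the paper}
Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:random} records two properties of $G(n,m)$. Section~\ref{sec:slice} proves Theorem~\ref{thm:upper}. Section~\ref{sec:min} reduces Theorem~\ref{thm:ineq} to two lemmas, which are proved in Sections~\ref{sec:many} and~\ref{sec:few}. Appendix~\ref{sec:lower} proves Theorem~\ref{thm:lower}, and Appendix~\ref{sec:calc} contains the calculus needed in Section~\ref{sec:few}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Partitions}
For a matrix $Q$ write $Q(S,T)=\sum_{u\in S,v\in T}Q(u,v)$. Let $\cP=(V_a)$ be a partition of the vertices of a graph $G$. For a symmetric $Q$ that is constant on each block $V_a\times V_{a'}$, define the \emph{deficits}
\[
\df_{aa'}=\max_{S\subseteq V_a,\,T\subseteq V_{a'}}\big(Q(S,T)-A_G(S,T)\big),\qquad \df(G,Q)=\sum_{a,a'}\df_{aa'} .
\]
They do not grow when we decrease $Q$ or pass to an induced subgraph. Let $Q_\cP$ be the matrix of block averages of $A_G$, and let $U_\cP$ be the step kernel of $\frac{n^2}{2m}Q_\cP$. Since $A_G-Q_\cP$ sums to zero on each block, $U_G$ and $U_\cP$ are within cut distance $\df(G,Q_\cP)/m$.

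\subsection{Kernels and exponential polynomials}

\begin{fact}[see \cite{Lovasz,CV}]\label{fact:compact}
The kernels bounded by a given constant form a compact space under the cut distance. On this space $\tau$ is continuous and $H$ is lower semicontinuous.
\end{fact}

\begin{fact}\label{fact:rows}
Let $F:[0,1]^2\to[0,c]$ be symmetric with mean $\mu$. Then $2\Var_x\big(\int F(x,y)\,dy\big)\le\Var F\le\mu(c-\mu)$.
\end{fact}

The first inequality holds because the projections of $F-\mu$ onto functions of $x$ and onto functions of $y$ are orthogonal. The next fact follows from Rolle's theorem.

\begin{fact}\label{fact:zeros}
Let $p_i$ be nonzero real polynomials and $c_i$ distinct reals. Then $\sum_ip_i(X)e^{c_iX}$ has at most $\sum_i(\deg p_i+1)-1$ real zeros, counted with multiplicity.
\end{fact}

\section{Properties of the Random Graph}\label{sec:random}

\begin{lemma}\label{lem:cost}
Fix a partition $\cP$ of $[n]$ and a kernel $U$. In $G(n,m)$ we have $\Pr[U_\cP=U]\le e^{-mH(U)+O(n)}$.
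\end{lemma}
\begin{proof}
Draw $m$ independent uniform ordered pairs of vertices. They form a simple graph with probability $e^{-O(n)}$, and given this event the graph is $G(n,m)$. The numbers of pairs joining each unordered pair of parts are multinomial. The outcome corresponding to $U$ has relative entropy $H(U)$, so its probability is at most $e^{-mH(U)}$.
\end{proof}

The second property is a sparse regularity lemma with the usual increment proof; compare \cite{Scott}.

\begin{lemma}\label{lem:reg}
For each $\varepsilon>0$ there is $k=k(\varepsilon,b)$ such that the following holds for large $n$. Suppose that $G$ has $m$ edges and $H(U_\cP)\le1$ for all $\cP$ with at most $k$ parts. Then every bipartition has a refinement $\cP$ with at most $k$ parts and $\df(G,Q_\cP)\le\varepsilon n^{3/2}$.
\end{lemma}
\begin{proof}
If the deficit is larger, refine $\cP$ to $\cP'$ by all the maximizing sets $S,T$. Then $\|U_{\cP'}-U_\cP\|_1\ge\varepsilon n^{3/2}/(2m)$. By Pinsker's inequality, $H(U_{\cP'})-H(U_\cP)=\int U_{\cP'}\log(U_{\cP'}/U_\cP)\ge\varepsilon^2/(3b^2)$. This can happen at most $3b^2/\varepsilon^2$ times.
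\end{proof}

\section{Top Links in the Slices of a Neighborhood}\label{sec:slice}

Theorem~\ref{thm:upper} rests on the following estimate. It is important that $\varepsilon$ does not depend on the number of parts.

\begin{lemma}[Independent sets in a slice]\label{lem:slice}
For all $M\ge1$ and $\delta>0$ there is $\varepsilon>0$ such that the following holds for large $n$. Let $F$ be a graph with at most $n$ vertices, maximum degree at most $M\sqrt n$, and a vertex partition $(V_a)$. Let $Q$ be symmetric and constant on blocks, with $0\le Q\le M/\sqrt n$ and $\df(F,Q)\le\varepsilon n^{3/2}$. Fix integers $0\le n_a\le M|V_a|/\sqrt n$, and let $S$ be uniform among the sets with $|S\cap V_a|=n_a$ for all $a$. Then
\[
\Pr[S\text{ is independent in }F]\le\exp\big(-\tfrac12Q(S,S)+\delta\sqrt n\big).
\]
Here $Q(S,S)$ depends only on the numbers $n_a$.
\end{lemma}

We first derive the theorem from the lemma.

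\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $M_0=e^{12}$ and $M_1=2bM_0$, and fix $\delta>0$. Take an integer $M\ge M_1$ that is large in terms of $b$ and $\delta$. Then take $\varepsilon$ small in terms of $b,M,\delta,\eta$, and take $k$ from Lemma~\ref{lem:reg}. By Lemma~\ref{lem:cost} and a union bound, the hypothesis of Lemma~\ref{lem:reg} fails with probability at most $e^{-m+O(n)}$. This is negligible, because $\phi+\eta<3$.

Otherwise, let $V_0$ be the set of vertices of degree above $M\sqrt n$, so that $|V_0|\le2bn/M$. Apply Lemma~\ref{lem:reg} to $V_0$ and its complement. There are $e^{O(n)}$ possibilities for $V_0$, $\cP$ and $U=U_\cP$, so we may fix them, with $H(U)\le1$. Let $\widetilde U=\min(U,M_0)$. Let $Q$ be the matrix $\frac{2m}{n^2}\widetilde U$ with the rows and columns of $V_0$ set to zero, so that $Q\le M_1/\sqrt n$. Let $\cE$ be the event that $G$ is triangle-free, $\df(G,Q)\le\varepsilon n^{3/2}$, and all degrees outside $V_0$ are at most $M\sqrt n$. We claim that
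\begin{equation}\label{eq:poisson}
\Pr[\cE\mid U_\cP=U]\le\exp\big(-(b^3\tau(\widetilde U)/6-2\delta)n^{3/2}\big).
\end{equation}

Assume \eqref{eq:poisson} for now. With Lemma~\ref{lem:cost}, it shows that our choice of $(V_0,\cP,U)$ contributes at most $\exp(-(bJ/6-3\delta)n^{3/2})$, where $J=3H(U)+\beta\tau(\widetilde U)$. Put $p=1-\int\widetilde U$ and $U'=\widetilde U/(1-p)$. We have $1\ge H(U)\ge\int\widetilde U\log\widetilde U+12p$, so $p\le1/6$. Also $\int\widetilde U\log\widetilde U\ge(1-p)H(U')-p$. Hence
\[
J\ge(1-3p)J_\beta(U')+33p\ge\phi+\tfrac12\big(J_\beta(U')-\phi\big)+p .
\]
In particular $J\ge\phi$. If $J<\phi+\eta$, then $J_\beta(U')\le\phi+2\eta$ and $\|U-U'\|_1\le2p\le2\eta$, so $G$ is not far. Both assertions follow as $\delta\to0$.

To prove \eqref{eq:poisson}, cut $[n]$ into $M$ nearly equal intervals. Let $T_v$ be the set of vertices outside $V_0$ in the intervals before that of $v$. Condition on all the numbers $|N(v)\cap V_a\cap T_v|$, and on the status of every pair that is not of the form $uv$ with $u\in T_v$. These data determine $U_\cP$. Given them, the sets $N(v)\cap V_a\cap T_v$ are independent and uniform. Let $S_v$ contain, for each $a$, a random subset of $N(v)\cap V_a\cap T_v$ of size
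\[
n_{v,a}=\min\big\{|N(v)\cap V_a\cap T_v|,\ \lfloor Q(v,V_a\cap T_v)\rfloor\big\}.
\]
Reveal the vertices in order. As long as $\cE$ is still possible, Lemma~\ref{lem:slice} applies to $F=G[T_v]$, and $\cE$ requires $S_v$ to be independent. So $\cE$ has conditional probability at most $\exp(-\frac12\sum_vQ(S_v,S_v)+\delta n^{3/2})$.

We may assume that the data are compatible with $\cE$. Using the deficit bound once for each interval, we get $\sum_{v,a}(Q(v,V_a\cap T_v)-n_{v,a})\le M\varepsilon n^{3/2}+kn$. Therefore
\[
\sum_vQ(S_v,S_v)\ge\sum_v\sum_{u,u'\in T_v}Q(v,u)Q(u,u')Q(u',v)-2M_1^2(M\varepsilon n^{3/2}+kn).
\]
Only an $O_b(1/M)$ fraction of vertex triples meet $V_0$ or have two vertices in one interval. So the double sum equals $(b^3\tau(\widetilde U)/3+O_b(1/M)+o(1))n^{3/2}$, which proves \eqref{eq:poisson}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:slice}]
Let $A=A_F$ and $N=\sum_an_a\le M\sqrt n$. Draw independent vertices $x_1,\dots,x_N$, of which $n_a$ are uniform in $V_a$. They can be coupled to lie inside $S$. So for every $\zeta\in[0,1)$ the probability in question is at most
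\[
Z(\zeta)=\E\prod_{i<j}\big(1-\zeta A(x_i,x_j)\big).
\]
Let $\mu_\zeta$ be the law of $x=(x_1,\dots,x_N)$ reweighted by this product.

A top link of $\mu_\zeta$ is the law of two coordinates $x_i\in V_a$ and $x_j\in V_{a'}$ given all the others. It is proportional to $p_i(u)p_j(v)(1-\zeta A(u,v))$. Here $p_i$ is the probability vector on $V_a$ proportional to $(1-\zeta)^{\sum_{l\ne i,j}A(u,x_l)}$, and $p_j$ is defined in the same way on $V_{a'}$. Hence
\[
-(\log Z)'(\zeta)=\sum_{i<j}\E_{\mu_\zeta}\frac{A(x_i,x_j)}{1-\zeta A(x_i,x_j)}
=\sum_{i<j}\E_{\mu_\zeta}\frac{\ip{p_i}{Ap_j}}{1-\zeta\ip{p_i}{Ap_j}}\ge\frac12\,\E_{\mu_\zeta}\sum_{i\ne j}\ip{p_i}{Ap_j}.
\]

Fix $x$ and $R>0$. Call $V_a$ \emph{crowded} if $\sum_lA(x_l,V_a)>R|V_a|$. The crowded parts contain at most $M^2n/R$ vertices, and so at most $M^3\sqrt n/R$ coordinates. If $V_a$ is not crowded, Jensen's inequality bounds the normalizing constant of $p_i$ below by $|V_a|(1-\zeta)^R$. Thus $p_i\le(1-\zeta)^{-R}/|V_a|$. If neither $V_a$ nor $V_{a'}$ is crowded, it follows that
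\[
\ip{p_i}{Ap_j}\ge Q(x_i,x_j)-(1-\zeta)^{-2R}\frac{\df_{aa'}}{|V_a||V_{a'}|}.
\]
Summing over such pairs gives, for every $x$,
\[
\sum_{i\ne j}\ip{p_i}{Ap_j}\ge Q(S,S)-M^2-\frac{2M^5}{R}\sqrt n-(1-\zeta)^{-2R}M^2\varepsilon\sqrt n .
\]
Integrate over $\zeta\in[0,\zeta_0]$ and note that $Q(S,S)\le M^3\sqrt n$. The lemma follows by choosing $\zeta_0$ close to $1$, then $R$ large, then $\varepsilon$ small.
\end{proof}

\section{Properties of Minimizers}\label{sec:min}

Fix $M\ge100$. By Fact~\ref{fact:compact}, $H-\gamma(\tau)$ attains its minimum over the kernels bounded by $M$. The minimum is at most $0$, the value at $U_0$. By a \emph{minimizer} we mean a kernel that attains it and has $0<\tau<1$.

\begin{lemma}[Many triangles]\label{lem:many}
No minimizer has $\tau\ge0.27$.
\end{lemma}

\begin{lemma}[Few triangles]\label{lem:few}
A minimizer with $\tau\le0.27$ is a relabeling of $U_\rho$ for some $\rho\in[\rho_*,1)$.
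\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
If $\tau(U)=0$, the support of $U$ has measure at most $1/2$ by Mantel's theorem, so $H(U)\ge\log2=\gamma(0)$. If $\tau(U)\ge1$ then $H(U)\ge0\ge\gamma(\tau(U))$, with equality only for $U_0$. With the two lemmas, this shows that the minimum is $0$ and identifies the equality cases. Since $M$ is arbitrary, the theorem follows.
\end{proof}

From now on $U$ is a minimizer, viewed also as an operator on $L^2[0,1]$. Put
\[
\beta=-3\gamma'(\tau),\qquad z=\beta\tau/2,\qquad K=6+8z .
\]
Define the codegrees, the triangle degrees and the centered degrees by
\[
\sigma(x,y)=\int U(x,x')U(x',y)\,dx',\quad T(x)=\int U(x,y)\sigma(x,y)\,dy,\quad f(x)=\int U(x,y)\,dy-1,
\]
and let $D=\|f\|_2^2$. With respect to the constants and their orthogonal complement,
\[
U=\begin{pmatrix}1&f^{\top}\\ f&B\end{pmatrix}.
\]
Let $\lambda\ge0$ be the top of the spectrum of $B$. Since $H\le\gamma(\tau)$ and $\gamma$ is convex,
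\begin{equation}\label{eq:J}
3H+\beta\tau\le\min_{t\in[0,1]}\big(3\gamma(t)+\beta t\big)\le\bar J:=\min(3\log2,\beta).
\end{equation}

\begin{lemma}\label{lem:opt}
Let $\log\kappa=H+\beta\tau$, so that $\log\kappa\le(\bar J+4z)/3$. Let $h(v)=v\log v-v+1$.
\begin{enumerate}
\item $U=\kappa e^{-\beta\sigma}$ almost everywhere.
\item $T=\tau(1-f/z)$ almost everywhere.
\item $B\preceq Kff^\top$. So $B$ has at most one positive eigenvalue, and $\lambda\le KD$.
\item $D\le z(\kappa/e-2z)/4$. If $\kappa\ge e$, then also $D\le H(h(\kappa)-H)/(2(1+\log\kappa)^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Because $\gamma$ lies above its tangent at $\tau$, the kernel $U$ also minimizes $J_\beta$ among kernels bounded by $M$.

(1) Moving from $U$ along segments shows that $U$ minimizes the strictly convex functional $U'\mapsto H(U')+\beta\int\sigma U'$ over these kernels. So $U=\min(M,\kappa'e^{-\beta\sigma})$ for some $\kappa'$. Let $p=\int_{\{U=M\}}U$. Then $p\log M\le H+1/e$, so $p\le1/4$. Also
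\[
(1-p)\log\kappa'=\int_{\{U<M\}}U(\log U+\beta\sigma)\le H+\beta\tau\le3\log2 .
\]
Thus $\kappa'\le16<M$, and so $p=0$ and $\kappa'=\kappa$.

(2, 3) Let $\psi$ be bounded with mean zero. Give the vertices the measure $(1+t\psi)\,dx$ and rescale $U$ to have mean one. For small $t$ this is equivalent to a kernel $U^t\le M$. Write $a=\ip\psi f$, $c=\ip\psi T$, $q=\ip\psi{U\psi}$ and $q'=\int\psi(x)\psi(y)U(x,y)\sigma(x,y)\,dx\,dy$. With $m_t=1+2ta+t^2q$, part (1) gives
\[
H(U^t)=\log\kappa-\beta\,\frac{\tau+2tc+t^2q'}{m_t}-\log m_t,\qquad
\tau(U^t)=\frac{\tau+3tc+3t^2q'+O(t^3)}{m_t^3}.
\]
Therefore
\[
J_\beta(U^t)-J_\beta(U)=-3(\beta c+2a)t+(6a^2-6\beta ac+12\beta\tau a^2-3q)t^2+O(t^3).
\]
So $\beta c=-2a$ for all $\psi$, which is (2). The second coefficient is then $3(Ka^2-q)$, and it must be nonnegative, which is (3).

(4) Apply Fact~\ref{fact:rows} to $\beta U\sigma=U\log(\kappa/U)\in[0,\kappa/e]$, whose row means are $2z-2f$. Then apply it to $h(U)\in[0,h(\kappa)]$, whose row means are $H+(1+\log\kappa)f$.
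\end{proof}

\section{Minimizers with Many Triangles}\label{sec:many}

We prove Lemma~\ref{lem:many} using four inequalities in one variable.

\begin{lemma}\label{lem:q}
For each row of the table below and all $X\ge X_0$,
\[
q(X):=X^2-a_1(X+e^{-X}-1)+a_2\,h(e^{-X})-a_3(e^{-X}-1)^2\ge0 .
\]
\end{lemma}
\[
\begin{array}{c|cccc|ccc}
\text{row}&X_0&a_1&a_2&a_3&q(X_0)>&X_1\approx&q(X_1)>\\\hline
1&-2.02&12&29.45&4.8&0.5&5.72&0.06\\
2&-1.62&11&24.85&4.75&0.5&5.11&0.06\\
3&-1.39&10&20.15&4.1&0.1&4.48&0.04\\
4&-1.19&9.2&16.75&3.53&0.06&3.93&0.04
\end{array}
\]

\begin{proof}[Proof of Lemma~\ref{lem:many}]
Suppose that $y=1-\tau\in(0,0.73]$. Then $\beta=\beta_*$, $H\le\beta y/3$ and $\log\kappa\le\beta(1-2y/3)$. Choose a row of the following table with $y\in[\underline y,\bar y]$. Its last five columns are explained below.
\[
\begin{array}{c|ccc|ccccc}
\text{row}&[\underline y,\bar y]&\bar D&\bar\lambda&\omega&\Gamma&\Phi(\bar y)<&\text{left}<&\text{right}>\\\hline
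1&[0,0.3]&0.058&0.82&0.30&4.89&-0.017&0.106&0.176\\
2&[0.3,0.47]&0.063&0.74&0.41&3.80&-0.020&0.143&0.173\\
3&[0.47,0.62]&0.054&0.56&0.54&2.42&-0.017&0.108&0.122\\
4&[0.62,0.73]&0.042&0.385&0.65&1.29&-0.008&0.068&0.069
\end{array}
\]

In each row $\log\kappa\le-X_0$. We also have $D\le\bar D$. In rows 3 and 4 this is the first bound of Lemma~\ref{lem:opt}(4), with $\log\kappa\le(\beta+4z)/3$; the resulting function increases with $z$. In rows 1 and 2 we have $\kappa\ge e^{\beta\tau}>e$, and we use the second bound. It increases with $\kappa$, and $\log\kappa\le\beta-2H$ by \eqref{eq:J}. The resulting function of $H$ is below $0.058$ on $[0,0.202]$ and below $0.063$ on $[0,0.316]$. In all rows it follows that $\lambda\le K\bar D\le\bar\lambda$.

Integrate Lemma~\ref{lem:q} with $X=-\log U$. This function has mean $\beta(y+D)-H$ and variance $\beta^2\Var\sigma$, and $\int h(U)=H$. The result increases with $H$, so we may replace $H$ by $\beta y/3$. With $c_1=(2a_1-a_2)/(3\beta)$, $c_2=a_1/\beta$ and $c_3=a_3/\beta^2$, we obtain
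\begin{equation}\label{eq:moment}
0\le\Var\sigma-c_3\Var U+(2y/3+D)^2-c_1y-c_2D .
\end{equation}
The block form of $U$ gives
\begin{gather*}
\Var U=2D+\tr B^2,\qquad \tau=1+3D+3\ip f{Bf}+\tr B^3,\\
\Var\sigma=2D+D^2+4\ip f{(B+B^2)f}+\tr B^4 .
\end{gather*}

Let $-\theta_i$ be the negative eigenvalues of $B$. Then $\sum\theta_i^3=y+v$, where
\[
v=3D+3\ip f{Bf}+\lambda^3\le\bar v:=3\bar D(1+\bar\lambda)+\bar\lambda^3 .
\]
In particular all $\theta_i\le1.1$. Also $v\ge0$: this is clear if all $\theta_i\le1$, and otherwise $y+v>1$. Let $\Omega(t)=t^{4/3}-c_3t^{2/3}$, a convex function. In each row $\omega\ge(\Omega(\bar y+\bar v)-\Omega(\bar y))/\bar v$. By monotonicity of $\ell^p$ norms,
\[
\sum_i(\theta_i^4-c_3\theta_i^2)\le\Omega(y+v)\le\Omega(y)+\omega v .
\]

Substitute these relations in \eqref{eq:moment}. The polynomial $(4+3\omega)t+4t^2$ is nonpositive on $[-1.1,0]$, so its largest value on the spectrum of $B$ is at $\lambda$. In each row $\Gamma\le c_2-2+2c_3-3\omega-4\bar y/3-2\bar D$. With $\Phi(y)=\Omega(y)+4y^2/9-c_1y$ we get
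\begin{equation}\label{eq:final}
0\le\Phi(y)+\big((4+3\omega)\lambda+4\lambda^2-\Gamma\big)D-\lambda^2(c_3-\omega\lambda-\lambda^2).
\end{equation}

The function $\Phi$ is convex, with $\Phi(0)=0$ and $\Phi(\bar y)<0$. So $\Phi(y)<0$. The last two columns of the table bound the two sides of
\[
\big((4+3\omega)t+4t^2-\Gamma\big)_+\bar D\le t^2(c_3-\omega t-t^2)
\]
at $t=\bar\lambda$. After division by $t^2$ the right side decreases in $t$. The left side is then nondecreasing up to $2\Gamma/(4+3\omega)$, which exceeds $\bar\lambda$. So the inequality holds at $t=\lambda$ too, and \eqref{eq:final} is impossible.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:q}]
By Fact~\ref{fact:zeros}, $q'$ has at most four zeros. We have $q(0)=q'(0)=0$ and $q''(0)=2-a_1+a_2-2a_3>0$. There is a second local minimum at the listed point $X_1$. One local maximum lies in $(0,X_1)$, and another is negative because $q(-\infty)=-\infty$. These are all the critical points. So the minimum of $q$ on $[X_0,\infty)$ is $\min\{q(X_0),q(0),q(X_1)\}=0$.
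\end{proof}

\section{Minimizers with Few Triangles}\label{sec:few}

Let $U$ be a minimizer with $\tau\le0.27$. In \emph{Case I}, $\tau\le\tau_*$ and we set $\rho=(1-\tau)^{1/3}$. In \emph{Case II}, $\tau>\tau_*$ and we set $\rho=\rho_*$. In both cases $\beta=\artanh(\rho)/\rho^2$. Put $\Delta=\tau-(1-\rho^3)$, which is $0$ in Case I and lies in $(0,0.1222]$ in Case II. Let
\[
s=1.24,\quad\ell=s-\rho,\quad\xi_\pm=\beta\rho(1\pm\rho),\quad
A=\frac{s\rho(\xi_+-\xi_-)}{1-\xi_+\xi_-},\quad C=\frac{s(\xi_+-1)(1-\xi_-)}{1-\xi_+\xi_-}.
\]
For $v>0$ write $V=v-1$ and $Y=-\beta^{-1}\log(v/\sqrt{1-\rho^2})$, and define
\[
P(v)=(Y+\rho V)(Y-\ell V)-A(Y+\rho V)-C(VY+\rho^3).
\]
The constants $A$ and $C$ are chosen so that $P$ has double zeros at $v=1\pm\rho$. The next two lemmas are proved in Appendix~\ref{sec:calc}.

\begin{lemma}\label{lem:P}
We have $P>0$ on $(0,\kappa]\setminus\{1\pm\rho\}$. Moreover $A\ge4$, $s\le A-C\le1.56s$, and $k_0:=C(2+2/\beta)-A(1+\rho)\ge s$.
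\end{lemma}

\begin{lemma}\label{lem:apriori}
We have $D\le\min(0.19z,0.0335)$, $KD\le\min(\bar\lambda,0.274)$ and $f\ge-\alpha$, where
\[
(\bar\lambda,\alpha)=(1.11z,\ 0.365-0.5z)\text{ in Case I},\qquad(\bar\lambda,\alpha)=(0.156+\Delta,\ 0.285)\text{ in Case II}.
\]
Also $z\le0.1491$ in Case I and $z\le0.2722$ in Case II.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:few}]
Let $p(t)=t^2(t+\rho)(t-\ell)$, $p_1=p(1)\in[1.379,1.52]$ and $g=2+\rho-\ell\in[2.656,2.76]$. In Case II,
\[
p_1\approx1.37934,\quad g\approx2.65612,\quad A\approx6.7604,\quad C\approx4.8266,\quad k_0\approx1.2714,\quad z\approx0.14907+1.00813\Delta .
\]
Define $r$ by $\ip f{Bf}=rD$, with $r=0$ if $D=0$.

\medskip\noindent\emph{Step 1: integrating $P$ along rows.}
By Lemma~\ref{lem:opt}(1), at $v=U(x,y)$ we have $Y=\sigma(x,y)-1-\delta$, where $\delta=\Delta+(H-I(\rho))/\beta$. Since $0\le H\le\gamma(\tau)=I(\rho)-\beta\Delta/3$, we have $-0.35\le\delta\le2\Delta/3$. Let $(\lambda_i,u_i)$ be the orthonormal eigenpairs of $U$, and put
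\[
\Pi(x)=\int(\sigma+\rho U)(\sigma-\ell U)\,dy=\sum_ip(\lambda_i)u_i(x)^2 .
\]
The row means of $U$, $\sigma$ and $U\sigma$ are $1+f$, $1+f+Uf$ and $\tau-2f/\beta$. Therefore
\[
\int P(U(x,y))\,dy=\Pi(x)-p_1+\delta^2+A\delta-C\Delta-k_1f(x)-k_2(Uf)(x),
\]
where $k_1=2p_1-k_0-(C-g)\delta$ and $k_2=g+A-C+2\delta$. Integrate against the probability density $w=T/\tau=1-f/z$. This gives
\begin{equation}\label{eq:weighted}
0\le\iint w(x)P(U(x,y))=\int w\Pi-p_1+\delta^2+A\delta-C\Delta+(k_1-zk_2+k_2r)D/z .
\end{equation}

\medskip\noindent\emph{Step 2: the top eigenvalue.}
Let $L=1+\eta$ be the top eigenvalue of $U$. Write its nonnegative unit eigenfunction as $u=(1+\psi)/\sqrt{1+N}$, where $\int\psi=0$ and $N=\|\psi\|_2^2$. The eigenvalue equation reads $\eta=\ip f\psi$ and $(L-B)\psi=f$. Hence, using Jensen's inequality for the first bound,
\begin{equation}\label{eq:eta}
\frac D{L-r}\le\eta\le\frac D{L-\lambda},\qquad N\le\frac\eta{L-\lambda}.
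\end{equation}
Lemma~\ref{lem:apriori} now gives $\eta\le0.044$. Let $Z=\int fu^2$. Cauchy--Schwarz for the measure $(f+\alpha)\,dx$ gives $\alpha(Z+\alpha)\ge(\eta+\alpha)^2/(1+N)$. Put $c=1-\bar\lambda$, so that $c/\alpha\ge2.5$ and $N\le\eta/(c+\eta)$. Then
\begin{equation}\label{eq:Z}
Z\ge\eta\,\frac{(2+\eta/\alpha)(c+\eta)-\alpha}{c+2\eta}\ge\eta\Big(2-\frac\alpha c+1.19\eta\Big).
\end{equation}

\medskip\noindent\emph{Step 3: the other eigenvalues.}
Let $\Theta=(L^3-1+\lambda^3-\Delta)_+/3$ and $\nu=s\Theta/\rho^3\le0.077$. We claim that $p(t)+\nu t^3\le0$ for every eigenvalue $t\ne L$ of $U$.

By interlacing, at most one such $t$ is positive, and it is at most $\lambda$. For it, Lemma~\ref{lem:apriori} gives $(t+\rho)(\ell-t)/t\ge0.079>\nu$. For $-\rho\le t\le0$ the claim is clear. If $t=-\theta<-\rho$, then $\sum\lambda_i^3=\tau$ gives $\theta^3\le\rho^3+3\Theta$. So $\theta-\rho\le\Theta/\rho^2$, and $(\theta-\rho)(\theta+\ell)/\theta\le\nu$. This proves the claim.

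Since $T=\sum\lambda_i^3u_i^2$, we conclude that $\Pi\le(p(L)+\nu L^3)u^2-\nu T$. Now $\int wT=\tau\int w^2\ge\tau$, and $L^3\int wu^2=L^3(1-Z/z)\le1$ by \eqref{eq:Z}. As $1-\tau\le\rho^3$, we get
\begin{equation}\label{eq:Pi}
\int w\Pi\le p(L)(1-Z/z)+s\Theta .
\end{equation}

The right side of \eqref{eq:weighted} increases with $\delta$ on $[-0.35,2\Delta/3]$. Indeed, its derivative is $2\delta+A-(C-g+2z-2r)D/z$, and we have $A\ge\max(4,C)$, $D/z\le0.19$ and $r\ge-L$. So from now on we set $\delta=2\Delta/3$, also in $k_1$ and $k_2$. Then $\delta^2+A\delta-C\Delta\le-0.265\Delta$. Combining \eqref{eq:weighted} and \eqref{eq:Pi} gives
\begin{equation}\label{eq:master}
p(L)Z+z\iint wP(U)\le z(p(L)-p_1)+zs\Theta+(k_1-zk_2+k_2r)D-0.265z\Delta .
\end{equation}

\medskip\noindent\emph{Step 4: the degrees are constant.}
Suppose that $D>0$, so that $\eta>0$. From $\eta\le0.044$, $\lambda\le KD$ and \eqref{eq:Z} we have
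\begin{align*}
p(L)Z&\ge\eta\big(p_1(2-\alpha/c)+10.3\eta\big),& p(L)-p_1&\le\eta(2p_1+g+8.3\eta),\\
\Theta&\le\eta(1-7.57\Delta+1.02\eta)+K\bar\lambda^2D/3,& 0.265\Delta&\ge6.02\Delta\eta .
\end{align*}
The total coefficient of $D$ in \eqref{eq:master} is then at most $k+k_2r$, where
\[
k_1-zk_2+\frac{zsK\bar\lambda^2}3\le k:=\begin{cases}2p_1-s-zk_2+0.013&\text{in Case I},\\0.815-5.77\Delta&\text{in Case II}.\end{cases}
\]
Here $0<k<k_2$. So \eqref{eq:eta} gives $(k+k_2r)D\le(k+k_2r_+)(1-r_++\eta)\eta$. It also gives $r_+\le1.044K\eta$, because $r\le KD$. Moreover, $k+k_2\bar\lambda$ is at most $1.9$ in Case I and at most $1.532-0.8\Delta$ in Case II.

Divide \eqref{eq:master} by $\eta$ and move the remaining multiples of $\eta$ to the left. They add up to
\[
\big(10.3-(8.3+1.02s)z-k-k_2r_+\big)\eta\ge c_0r_+,
\]
where $c_0=0.92$ in Case I and $c_0=0.72$ in Case II. The function $t\mapsto(k+k_2t)(1-t)-c_0t$ increases on $[0,\bar\lambda]$, so we may replace $r_+$ by $\bar\lambda$. We arrive at
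\begin{equation}\label{eq:star}
p_1\Big(2-\frac\alpha{1-\bar\lambda}\Big)+c_0\bar\lambda\le z\big(2p_1+g+s(1-7.57\Delta)-6.02\Delta\big)+(k+k_2\bar\lambda)(1-\bar\lambda).
\end{equation}

In Case II the left side of \eqref{eq:star} is at least $2.292-0.65\Delta+0.72(0.156+\Delta)>2.40$. The right side is at most $2.286+2.22\Delta-14.6\Delta^2<2.38$, a contradiction.

In Case I, \eqref{eq:star} implies
\[
s(1-\bar\lambda)+0.92\bar\lambda\le p_1\Big(\frac\alpha{1-\bar\lambda}+2z-2\bar\lambda\Big)+z(g+s)+k_2(\bar\lambda-z)+0.013 .
\]
Use $\alpha/(1-\bar\lambda)\le0.365-0.09z$, $p_1\le1.52$, $g+s\le4$ and $k_2\le4.7$. We get $1.24-0.36z\le0.57+4.05z$, so $z>0.151$. This contradicts Lemma~\ref{lem:apriori}.

\medskip\noindent\emph{Step 5: identifying $U$.}
We now know that $D=0$. Thus $\eta=\lambda=Z=\Theta=0$ and $w=1$. Then \eqref{eq:master} forces $\Delta=0$ and $P(U)=0$ almost everywhere. So $|U-1|=\rho$, which gives $\tr B^2=\rho^2$. On the other hand $\tr B^3=\tau-1=-\rho^3$. Hence $B=-\rho\chi\chi^\top$ for a unit function $\chi$ of mean zero, and $|U-1|=\rho$ forces $\chi=\pm1$.
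\end{proof}

\appendix

\section{The Lower Bound}\label{sec:lower}

We use a R\"odl nibble with boundedly many rounds, analyzed by a branching process as in \cite{Spencer}. A guided random process also gives the lower bound in \cite{JPPS3}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Fix a small $\delta>0$ and let $b'=(1+\delta)b$. Split $[n]$ into two halves. A pair has class $0$ if it lies inside a half, and class $1$ otherwise. Put $W_0=b'(1-\rho)$, $W_1=b'(1+\rho)$, $s_0=(W_0^2+W_1^2)/2$ and $s_1=W_0W_1$. For a large constant $R$ and $0\le r<R$ let $q_{j,r}=\exp(-s_jr^2/R^2)$.

Start from the empty graph. In round $r$, propose each pair of class $j$ independently with probability $W_j/(Rq_{j,r}\sqrt n)$. Add all proposed pairs that were \emph{open} at the start of the round, meaning nonadjacent and with no common neighbor.

We claim that a pair of class $j$ is open at the start of round $r$ with probability $q_{j,r}+o(1)$. With high probability the pair $uv$ itself is never proposed. To decide whether it is open, find all $w$ such that $uw$ and $vw$ were both proposed in earlier rounds. Then ask recursively whether these two pairs were open when proposed. The recursion has depth at most $R$.

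Suppose that boundedly many vertices have been found so far. All we know about any other vertex $w$ is that it failed boundedly many earlier tests. This changes its chance of passing a new test, with given proposal rounds, by a factor $1+o(1)$. If it passes, then with high probability it has no further proposals to the vertices already found. So the exploration converges in total variation to a multitype Poisson Galton--Watson tree. In the tree, by induction on $r$, a pair of class $j'$ is added in each earlier round with intensity $W_{j'}/(R\sqrt n)$. The number of common neighbors of the root is therefore Poisson with mean $s_jr^2/R^2$, which proves the claim.

The same exploration shows that two disjoint pairs are asymptotically independent. By Chebyshev's inequality, with high probability every round $r$ starts with $N_{j,r}=(q_{j,r}+o(1))n^2/4$ open pairs of class $j$, and adds $k_{j,r}=(W_j+o(1))n^{3/2}/(4R)$ of them. Every triangle of the final graph has two edges from the same round, so the expected number of triangles is $O_b(n^{3/2}/R)$. Call a history \emph{good} if the above estimates hold and there are at most $\delta m/2$ triangles. For large $R$ the history is good with probability at least $1/2$.

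Given the past and $k_{j,r}$, the added pairs form a uniform subset of the open ones. So each history has probability at most $\prod_{j,r}\binom{N_{j,r}}{k_{j,r}}^{-1}$. A graph $G$ with $|G|$ edges comes from at most $R^{|G|}$ histories. Summing over the final graphs of good histories, we get
\begin{align*}
n^{-3/2}\log\sum_Gn^{-|G|/2}&\ge\sum_{j,r}\frac{W_j}{4R}\log\frac{e\,q_{j,r}}{W_j}-o(1)\\
&\ge\frac{b'}2\log\frac e{b'}-\frac{b'}2I(\rho)-\frac{b'^3}6(1-\rho^3)-o(1).
\end{align*}
Each such $G$ has $(1+\delta+o(1))m$ edges, so it contains a triangle-free graph $G'$ with exactly $m$ edges. For a given $G'$, the sum of $n^{-(|G|-m)/2}$ over these $G$ is at most
\[
\sum_{i\le2\delta m}\binom{n^2}in^{-i/2}=\exp\big(O_b(\delta\log(1/\delta))\,n^{3/2}\big).
\]
Finally, $n^{-m/2}\binom{\binom n2}m=\exp((\frac b2\log\frac eb+o(1))n^{3/2})$. The theorem follows as $\delta\to0$.
\end{proof}

\section{Estimates in One Variable}\label{sec:calc}

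\begin{proof}[Proof of Lemma~\ref{lem:apriori}]
In Case I, $2z$ is the product of $(1-\rho)\artanh\rho$ and $(1+\rho+\rho^2)/\rho^2$. Both decrease on $[\rho_*,1)$, so $z\le\beta_*\tau_*/2<0.1491$. In Case II, $0.149\le z\le0.135\beta_*<0.2722$.

Let $\bar\kappa=2e^{4z/3}$ in Case I and $\bar\kappa=e^{(\beta_*+4z)/3}$ in Case II. Lemma~\ref{lem:opt} gives $\kappa\le\bar\kappa$ and $D\le z(\bar\kappa/e-2z)/4$. The stated bounds on $D$ and on $KD=(6+8z)D$ are bounds on these explicit functions of $z$.

Let $d=1+f(x)$. By Lemma~\ref{lem:opt}(2) and Jensen's inequality,
\[
2+2z=2d+\int U\log(\kappa/U)\,dy\le d\big(2+\log(\bar\kappa/d)\big).
\]
The right side increases with $d$ on $(0,1]$, so it suffices to show that the inequality fails at $d=1-\alpha$. There the right side is convex in $z$, so only the endpoints need checking. The inequality fails at $z=0$ and $z=0.15$ in Case I, and at $z=0.149$ and $z=0.2722$ in Case II.
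\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:P}]
Write $a=\artanh\rho>1.81$, $\xi=\beta\rho=a\coth a>1.91$ and $\pi=\xi_+\xi_-=(a/\sinh a)^2$. Then $\xi_-=2a/(e^{2a}-1)$ and $\xi_+=\xi_-+2a$. In particular $A\ge2s\rho a\ge4$. Expanding the definitions gives
\[
\frac{A-C}s=1+\frac{2\pi(1-1/\xi)}{1-\pi},\qquad
\frac{k_0}s=2\Big(1-\frac1\xi\Big)+\frac{2(1-\rho)(\xi-1)^2}{\xi(1-\pi)} .
\]
The logarithmic derivatives in $a$ of $\pi$ and of $1-1/\xi$ are below $-0.89$ and $0.58$ respectively. So the first expression is largest at $\rho_*$, where it is below $1.56$. The second is at least $1$ if $\xi\ge2$. If $\xi<2$, then $\rho<0.958$ and $\pi>0.33$, and it is at least $0.952+0.054>1$.

As a function of $X=-\log v$, $P$ lies in the span of $1,X,X^2,e^{-X},Xe^{-X},e^{-2X}$. By Fact~\ref{fact:zeros} it has at most five zeros, and four of them are at $v=1\pm\rho$. Also $P(0^+)=+\infty$ and $P(\infty)=-\infty$. So it suffices to find one $v\ge\kappa$ with $v>1+\rho$ and $P(v)>0$.

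In Case II we have $\kappa<2.82$, and $v=1.45(1+\rho_*)$ gives $P(v)>0.008$.

In Case I, $H\le I(\rho)$ gives $\kappa\le(1+\rho)e^{\beta(1-\rho^2)}<1.25(1+\rho)$. Take $v=(1+t)(1+\rho)$ with $t=1/4$. Put $l=\log(1+t)$ and $\Lambda=(1-\xi_-)/(1-\pi)$. Then
\[
P(v)=s\Lambda(1+\rho)\Big[\Big(\rho+\rho^2-\frac1\beta\Big)tl-2\rho^2(t-l)\Big]-\Big(\rho(1+\rho)t-\frac l\beta\Big)\Big(\ell(1+\rho)t+\frac l\beta\Big).
\]
The last product is at most $(s(1+\rho)t)^2/4$. So $P(v)>0$ provided that
\[
\Lambda(\rho)F(\rho)>0.3474,\qquad\text{where }F(\rho)=\frac{\rho-1/\beta+0.037\rho^2}{1+\rho}.
\]
The function $F$ increases with $\rho$. The function $\Lambda$ decreases to $1$. Indeed, $1-1/\Lambda=\xi_-(\xi_+-1)/(1-\xi_-)$, and the logarithmic derivatives in $a$ of $\xi_-$ and of $\xi_+-1$ are below $-1.4$ and $0.75$. It therefore suffices to check $\Lambda(\rho')F(\rho)>0.3474$ for consecutive columns $\rho<\rho'$ of the following table, whose entries are rounded down.
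\[\small
\begin{array}{c|cccccccccc}
\rho&.948&.953&.959&.966&.973&.980&.987&.993&.998&1\\\hline
F&.2490&.2556&.2640&.2749&.2872&.3017&.3199&.3414&.3735&\\
\Lambda&&1.399&1.361&1.3167&1.269&1.218&1.161&1.104&1.042&1
\end{array}
\]
All nine products exceed $0.3475$.
\end{proof}

\end{document}
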